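\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\bbC{\mathbb{C}}
\def\bbD{\mathbb{D}}
\def\bbZ{\mathbb{Z}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\vac{{\bf 1}}
\def\ep{\epsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\<{\langle}
\def\>{\rangle}

\title{The renormalization group flow between\\ consecutive unitary minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zamolodchikov predicted in 1987 that the unitary minimal model $M_p$, perturbed by its field $\phi_{1,3}$,
flows to the model $M_{p-1}$. We construct this flow for all sufficiently large $p$.
The perturbed correlation functions converge when the short-distance and volume cutoffs are removed,
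and the limits satisfy the Osterwalder-Schrader axioms, including linear growth and clustering.
Their short-distance limit is given by $M_p$.
Their long-distance limit is a unitary conformal field theory with exactly the central charge of $M_{p-1}$,
in which the perturbing field is primary with exactly the weights of $\phi_{3,1}$.

The proof rests on a bound for all correlation functions which is uniform in $p$,
and on a convergent renormalization group map around an interacting fixed point.
\end{abstract}

\section{Introduction}

Two-dimensional conformal field theories (2d CFTs) \cite{BPZ84} owe much of their importance to the renormalization group.
A general quantum field theory (QFT) is expected to look like one CFT at short distances
and like another one, possibly trivial, at long distances.
The standard example with two interacting ends is due to Zamolodchikov \cite{Zam87} and to Ludwig and Cardy \cite{LC87}.
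The unitary minimal model $M_p$, of central charge $c_p=1-6/p(p+1)$, has a field $\phi_{1,3}$ of dimension slightly below $2$.
For large $p$, the beta function of its coupling has a zero near the origin,
and the leading correction to the central charge at this zero agrees with $c_{p-1}-c_p$.
This led to the prediction that the perturbed theory interpolates between $M_p$ and $M_{p-1}$,
and that $\phi_{1,3}$ turns into the field $\phi_{3,1}$ of $M_{p-1}$.
The prediction is the basic illustration of the $c$-theorem \cite{Zam86}, and it is supported by the Bethe ansatz \cite{AlZ91}.

On the mathematical side, the two ends are well understood.
They are full vertex operator algebras (full VOAs) \cite{HK07},
and Adamo, Moriwaki and Tanimoto showed that unitary full VOAs satisfy the Osterwalder-Schrader (OS) axioms
under regularity assumptions \cite{AMT24}.
One of their motivations was to have a framework that also contains the deformations of a CFT.
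Much less is known about those. Convergence of strongly relevant perturbations with an infrared cutoff was studied in \cite{CF94},
and a programme on the de Sitter space was started in \cite{JT23}.
The rigorous renormalization group has mostly been developed around free fields, see e.g.\ \cite{BY90,DH00}.
Non-Gaussian infrared fixed points were constructed for long-range models \cite{BMS03,GMR21},
and Abdesselam obtained a complete trajectory for one of them \cite{Abd07}.
These models have no local stress-energy tensor, and their fixed points are not identified with known CFTs.
To our knowledge, no flow from one minimal model to another has been constructed.

In this work, we construct Zamolodchikov's flow for all sufficiently large $p$.
We start from the conformal perturbation series with a hard core of radius $\ep$ in a disc of radius $R$.
After subtracting one-point functions, the correlation functions of $\phi_{1,3}$ and of the stress-energy tensor
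converge as $\ep\to0$ and $R\to\infty$, without any further renormalization and without passing to subsequences.
The limit is a Wightman theory with a unique vacuum. It has both a short-distance and a long-distance scaling limit,
and we determine the central charge and the critical exponent of the latter exactly (Theorem \ref{th:main}).

The first difficulty is that there is no functional integral to start from.
We replace it by an estimate: a correlation function is bounded by a product of one factor for each field,
depending only on its dimension and on the distance to its nearest neighbour, with constants independent of $p$.
The proof combines chessboard estimates \cite{FILS78} with the subalgebras spanned by $L_0,L_{\pm M}$,
which were used for the split property in \cite{MTW18}.
One step was suggested by positivity in the pillow geometry \cite{MSZ17}.
For chiral theories, boundedness of a single annulus with insertions is studied in depth by Henriques and Tener \cite{HT26}.
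We need control of the number of insertions and of $p$ as well.

With this estimate, the step of enlarging the hard core and applying the operator product expansion,
familiar from \cite{Kos74,LC87}, becomes an analytic map on a Banach space of polymer activities in the spirit of \cite{BY90}.
The trajectory stays in a small ball at all scales.
The second difficulty is that such an analysis only gives approximate values in the infrared.
We therefore construct a conserved stress-energy tensor, making the counting argument of \cite{Zam89} rigorous,
and prove the conformal Ward identities for the infrared limit.
The sum rule of \cite{Zam86,Car88} then locates the central charge within the discrete series of \cite{FQS86}.

This paper is organized as follows.
In Section \ref{prelim} we recall the minimal models and their correlation functions, and define the perturbation.
The main theorem is stated and proved in Section \ref{proof}.
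Section \ref{uniform} contains the uniform bound.
In Sections \ref{rg} and \ref{traj} we define the renormalization group map and find the trajectory.
The cutoffs are removed in Section \ref{cutoffs}, and the OS axioms and the two scaling limits are obtained in Section \ref{OS}.
Section \ref{stress} treats the stress-energy tensor and Section \ref{IR} identifies the infrared limit.
In Section \ref{outlook} we list what remains open.

\section{Preliminaries}\label{prelim}

\subsection{Notations}
We identify $\mathbb{R}^2$ with $\bbC$ and write $d^2x$ for the Lebesgue measure, $B(x,r)$ for open discs and $\bbD=B(0,1)$.
The letter $C$ denotes positive constants which may change from line to line.
These, and the constants in $O(\cdot)$, are independent of $p$ unless stated otherwise. We always take $p$ large.

\subsection{The minimal models}\label{minimal}
For $p\ge3$, $1\le r<p$ and $1\le s\le p$, put
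\[
 c_p=1-\frac6{p(p+1)},\qquad h_{r,s}(p)=\frac{((p+1)r-ps)^2-1}{4p(p+1)}.
\]
The irreducible Virasoro modules $L(c_p,h_{r,s}(p))$ are unitary \cite{GKO86}. We also use the converse.

\begin{theorem}[\cite{FQS86}]\label{th:FQS}
If $0<c<1$ and the Hermitian form of the Verma module of highest weight $(c,h)$ is positive semi-definite,
then $c=c_m$ and $h=h_{r,s}(m)$ for some $m,r,s$.
\end{theorem}

The diagonal model $M_p$ is the sum of $L(c_p,h)\otimes\bar L(c_p,h)$ over the distinct weights $h=h_{r,s}(p)$.
It is a full VOA \cite{HK07}. When its primary fields $\phi_{r,s}$ have unit two-point functions,
the structure constants are real \cite{DF85,FFK89}.
Hence the anti-linear map $\theta$ which fixes the $\phi_{r,s}$ and commutes with all $L_n,\bar L_n$ makes $M_p$ unitary in the sense of \cite{AMT24}.
By the fusion rules,
\[
 F=\bigoplus_{0\le j\le (p-1)/2}L(c_p,h_j)\otimes\bar L(c_p,h_j),\qquad h_j=h_{1,2j+1}(p)=\frac{j(pj-1)}{p+1},
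\]
is a subalgebra. It is simple, unitary and locally $C_1$-cofinite \cite[Section 2.2]{AMT24}.
The \textbf{dimension} and the \textbf{spin} are the eigenvalues of $H=L_0+\bar L_0$ and $L_0-\bar L_0$.
We write $\Delta_v$ for the dimension of a homogeneous vector $v$, and $F^h$ for the subspace $H\le h$, where always $h\ge1$.

Our fields are $\Upsilon=\{\phi,T,\bar T\}$, where $\phi=\phi_{1,3}$, $T=L_{-2}\vac$ and $\bar T=\bar L_{-2}\vac$. We put
\[
 \eta=\frac4{p+1},\qquad \Delta=\Delta_\phi=2-\eta,\qquad b=\<\phi,Y(\phi,1)\phi\>,
\]
and fix the sign of $\phi$ by $b>0$. We use the following facts.
\begin{itemize}
\item[(F1)] $b\to4/\sqrt3$ as $p\to\infty$. This is the value of the structure constant of \cite{DF85} used in \cite{Zam87,LC87}.
\item[(F2)] $H\ge\Delta$ on $\vac^\perp$, and $\dim F^h\le C^h$.
\item[(F3)] Each of $\phi$, $T$, $\bar T$, $L_{-1}\phi$, $\bar L_{-1}\phi$ spans the lowest eigenspace of $H$
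among the vectors of its spin in $\vac^\perp$. The next eigenvalue with that spin is larger by at least $1$.
\end{itemize}
The last two are read off from the formula for $h_j$, which gives $h_j\ge j^2/2$.
We fix an orthonormal basis $\{e_\alpha\}$ of $\theta$-fixed vectors with definite dimension $\Delta_\alpha$ and spin.
It contains $e_0=\vac$ and multiples of the vectors in (F3).

\subsection{Correlation functions}
The correlation functions $S$ of $F$ are symmetric real analytic functions of distinct points.
They equal $\<\vac,Y(v_1,x_1)\cdots Y(v_n,x_n)\vac\>$ for $|x_1|>\cdots>|x_n|$ \cite[Section 2.2]{AMT24}.

It is convenient to attach a coordinate to each field.
Germs $g$ of conformal maps fixing $0$ act on $F$ by operators $U(g)$ which preserve each $F^h$.
The vector field $\xi z^{n+1}\partial_z$, $n\ge0$, acts as $\xi L_n+\bar\xi\bar L_n$ \cite[Section 6.3]{FBZ04}.
An \textbf{insertion} $[f,v]$ consists of a conformal germ $f$ at $0$ and a vector $v\in F$,
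with $[f\circ g,v]=[f,U(g)v]$. We write $v(x)=[x+z,v]$.
A conformal map acts on insertions by composition, and an anti-conformal map $\sigma$ acts anti-linearly by
$\sigma[f,v]=[z\mapsto\sigma f(\bar z),\theta v]$.
The letter $X$ denotes a product of insertions at distinct points.

A family of germs is \textbf{compact} if they are holomorphic and uniformly bounded on a fixed disc,
with $|f'(0)|$ bounded below. A family of products is compact if its germs are, and its points stay uniformly apart.
On a compact family of germs fixing $0$,
\begin{equation}\label{eq:coord}
 \|U(g)|_{F^h}\|\le C^h .
\end{equation}
Indeed, this is clear for linear maps, so we may assume that $g'(0)=1$ and that $g$ is close to the identity on $B(0,3)$.
The path $g(sz)/s$ is then generated by vector fields with Taylor coefficients $O(2^{-n})$.
Now use $\|L_n|_{F^h}\|\le Cn^{3/2}h$ \cite{GW85} and Gronwall's inequality.

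\begin{proposition}\label{pr:basic}
\begin{enumerate}
\item $S$ is invariant under M\"obius maps, and $S(\sigma X)=\overline{S(X)}$ for every reflection $\sigma$ in a line or a circle.
\item For $X$ in $\bbD$ there is a vector $\Psi(X)$ in the completion of $F$, depending smoothly on the points, such that
$\Psi(v(0))=v$, $\Psi(rX)=r^H\Psi(X)$ for $0<r\le1$, and
\[
 \<\Psi(X'),\Psi(X)\>=S(\sigma_0X'\cdot X),\qquad \sigma_0(z)=1/\bar z.
\]
\item If $g_s$ is the flow of $\sum_{n\ge0}\xi_nz^{n+1}\partial_z$, a finite sum, then
$\frac d{ds}\Psi(g_sX)=\sum(\xi_nL_n+\bar\xi_n\bar L_n)\Psi(g_sX)$ as long as $g_sX$ lies in $\bbD$.
\end{enumerate}
\end{proposition}
\begin{proof}
For quasi-primary fields, M\"obius invariance is proved in \cite[Section 2.4]{AMT24}, and all other fields are derivatives of these.
The identity for $\sigma(z)=\bar z$ says that $\theta$ is an automorphism.
For points of distinct moduli, $\Psi(X)$ is constructed in \cite[Section 3.3]{AMT24}.
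It extends smoothly to all configurations because its scalar products are smooth functions.
The last statement is the commutator formula for $L_n$ and $Y(v,x)$.
\end{proof}

In particular, $S$ is reflection positive for every line and every circle, and automorphisms of $\bbD$ act unitarily.
If $X$ lies in $B(o,r)$ and $X'$ outside its closure, we obtain the operator product expansion (OPE)
\begin{equation}\label{eq:OPE}
 S(X'X)=\sum_\alpha c_\alpha(X,o)\,S(X'e_\alpha(o)),\qquad c_\alpha(X,o)=r^{\Delta_\alpha}\<e_\alpha,\Psi((X-o)/r)\>.
\end{equation}
The coefficients do not depend on $r$, and $c_0(X,o)=S(X)$.

\subsection{The perturbation and the OS axioms}
Let $\la>0$, let $\Omega\subset\bbC$ be bounded, and let $X=v_1(y_1)\cdots v_n(y_n)$ with $v_i\in\Upsilon$. We define
\begin{equation}\label{eq:series}
 Z_{\ep,\Omega}(X)=\sum_{m\ge0}\frac{(-\la)^m}{m!}\int S\big(X\,\phi(x_1)\cdots\phi(x_m)\big)\,d^2x_1\cdots d^2x_m .
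\end{equation}
The integral is over the points $x_j\in\Omega$ at distance more than $\ep$ from each other and from the $y_i$.
The sum is finite, and it is continuous in the $y_i$.
We will see that $Z_{\ep,\Omega}(1)\ne0$ for the cutoffs in question. With $\<X\>=Z_{\ep,\Omega}(X)/Z_{\ep,\Omega}(1)$ we put
\[
 S_{\ep,\Omega}(X)=\Big\<\prod_i\big(v_i(y_i)-\<v_i(y_i)\>\big)\Big\>.
\]
Thus $S_{\ep,\Omega}$ has vanishing one-point functions, and its truncated functions of order $n\ge2$ are those of $\<\cdot\>$.

We use the OS axioms in the form of \cite[Section 2.5]{AMT24}: Euclidean covariance, symmetry,
reflection positivity for $x\mapsto-\bar x$, clustering, and linear growth.
The last one asks for $|S_n(f)|\le C(n!)^{C}|f|_{sn}$ with a fixed $s$, where $|f|_m$ are the Schwartz norms
and $f$ vanishes with all derivatives at coinciding points.
These axioms imply the Wightman axioms and real analyticity at distinct points \cite{OS73,OS75}.

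We say that a family $S^*$ satisfies the \textbf{conformal Ward identities} with central charge $c$ and weight $h$ if,
for all $X$ as above,
\begin{equation}\label{eq:Ward}
 S^*(T(x)X)=\sum_i\Big(\frac{h_i}{(x-y_i)^2}+\frac{\partial_{y_i}}{x-y_i}\Big)S^*(X)
 +\sum_{i:\,v_i=T}\frac{c/2}{(x-y_i)^4}S^*(X_{\hat\imath}),
\end{equation}
this function is $O(x^{-4})$ at infinity, and the same holds with the two chiralities exchanged.
Here $h_i=h,2,0$ for $v_i=\phi,T,\bar T$, and $X_{\hat\imath}$ is $X$ without its $i$-th factor.
The decay at infinity is equivalent to infinitesimal M\"obius covariance.

\section{Proof of the existence of the flow}\label{proof}

\begin{theorem}\label{th:main}
There is $p_0$ such that the following holds for all $p\ge p_0$ and all $\la>0$.
All limits are locally uniform on configurations of distinct points.
\begin{enumerate}
\item The limit $S^\la=\lim S_{\ep,B(0,R)}$ as $(\ep,R)\to(0,\infty)$ exists and satisfies the OS axioms.
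\item The short-distance limit is given by $M_p$:
\[
 \lim_{r\to0}r^{\sum\Delta_{v_i}}S^\la\big(v_1(ry_1)\cdots v_n(ry_n)\big)=S\big(v_1(y_1)\cdots v_n(y_n)\big).
\]
\item Put $\Delta^*_T=\Delta^*_{\bar T}=2$ and $\Delta^*_\phi=2h_{3,1}(p-1)=2\,\frac{p+1}{p-1}$. The long-distance limit
\[
 S^*\big(v_1(y_1)\cdots v_n(y_n)\big)=\lim_{r\to\infty}r^{\sum\Delta^*_{v_i}}S^\la\big(v_1(ry_1)\cdots v_n(ry_n)\big)
\]
exists, and $S^*(\phi(x)\phi(0))>0$. It satisfies the OS axioms and the conformal Ward identities
with central charge $c_{p-1}$ and weight $h_{3,1}(p-1)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For $p\ge p_0$, the functions $S^\la$ define a Wightman theory on $\mathbb{R}^{1+1}$ with a unique vacuum and no mass gap.
Its central charge is $c_p$ at short distances and $c_{p-1}$ at long distances.
\end{corollary}

The proof of the theorem occupies the rest of this section.
Parts 1 and 2, and the existence of $S^*$ with exponents not yet identified, are completed in Section \ref{OS}.
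Part 3 is completed in Section \ref{IR}.

\subsection{A uniform bound on the correlation functions}\label{uniform}

\begin{proposition}\label{pr:uniform}
There is a constant $C$, independent of $n$ and $p$, with the following property.
If $n\ge2$, $v_i\in F^{h_i}$ and $0<r_i\le\min_{j\ne i}|x_i-x_j|$, then
\[
 \Big|S\Big(\prod_{i=1}^n[x_i+r_iz,v_i]\Big)\Big|\le\prod_{i=1}^nC^{h_i}\|v_i\|.
\]
\end{proposition}

We proceed in four steps.
\begin{itemize}
\item[(a)] We bound the effect of mapping the disc onto a star-shaped subdomain.
\item[(b)] We prove the estimate for a fixed number of insertions.
\item[(c)] We prove it for a ring of equal insertions, uniformly in their number.
\item[(d)] We reduce a general configuration to rings by chessboard estimates.
\end{itemize}

For $X$ in the annulus $r<|z|<1$, define $A_r(X)\Psi(X')=\Psi(X\cdot rX')$ on the span of the vectors $\Psi(X')$.
This operator is well defined and closable, because the reflection of $X$ in the circle $|z|^2=r$ gives a formal adjoint.
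For $A=A_r(X)$, the sequence $\|(A^*A)^N\psi\|$ is log-convex in $N$. Therefore
\begin{equation}\label{eq:specrad}
 \|A\|^2\le\sup_\psi\limsup_{N\to\infty}\|(A^*A)^N\psi\|^{1/N},
\end{equation}
where $\psi$ runs through any subset of the domain with dense span.

\paragraph{(a) Star-shaped domains.}
For $M\ge2$ and $0<t\le1$, put $g_t(z)=t^{1/M}z\,(1-(1-t)z^M)^{-1/M}$.

\begin{lemma}\label{lm:star}
The map $g_t$ is univalent from $\bbD$ into $\bbD$, its image contains $0$ and all $z$ with $|z^M-\frac12|<\frac12$, and
$\|\Psi(g_tX)\|\le t^{-M/12}\|\Psi(X)\|$.
\end{lemma}
\begin{proof}
With $t=e^{-Ms}$, this is the flow of $-z(1-z^M)\partial_z$.
In the variable $q=z^M$ it is the M\"obius map $q\mapsto tq/(1-(1-t)q)$,
which maps $\bbD$ onto the disc with diameter $(-t/(2-t),1)$.
The operators $L_{\pm M}/M$ and $(L_0+c_p(M^2-1)/24)/M$ form a unitary positive energy representation of $\mathfrak{sl}_2$.
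Positivity of its translation generator reads
\[
 L_0-\tfrac12(L_M+L_{-M})\ge-c_p(M^2-1)/24,
\]
and the same holds for $\bar L$. Proposition \ref{pr:basic} now gives $\frac d{ds}\|\Psi\|^2\le\frac{M^2}6\|\Psi\|^2$.
\end{proof}

\paragraph{(b) A fixed number of insertions.}

\begin{lemma}\label{lm:fixed}
Let $X$ range over a compact family of products of $n$ insertions with unit vectors $v_i\in F^{h_i}$.
Then $|S(X)|\le\prod C^{h_i}$. If the points stay in a compact subset of $r<|z|<1$, then $\|A_r(X)\|\le\prod C^{h_i}$.
The constant depends on $n$, $r$ and the family of germs only.
\end{lemma}
\begin{proof}
Put $\Phi(v,v')=\Psi(v(\frac12)v'(-\frac12))$, and let $Q(h)<\infty$ be the supremum of its norm over unit vectors in $F^h$.
We apply Lemma \ref{lm:star} with $M=2$ and small $t$. Near $z=\frac12$ we have
\[
 g_t^{-1}(z)=1-t\,\frac{1-z^2}{2z^2}+O(t^2),
\]
and $g_t^{-1}$ is odd. The squared norm of $\Psi(g_t^{-1}(v(\frac12)v'(-\frac12)))$ is thus a four-point function
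with one pair near $1$ and one near $-1$.
The map $z\mapsto(1-z)/(1+z)$ sends these pairs to $\pm t'$ and $\pm1/t'$, with $t'/t\to3/4$.
By \eqref{eq:coord}, the four-point function equals $\<\Phi(u_1,u_2),(2t')^{2H}\Phi(u_3,u_4)\>$
with $u_i\in F^h$ of norm at most $C^h$, uniformly in $t$.
The vacuum component of $\Phi$ is a two-point function, bounded by $C^h$ by \eqref{eq:coord}.
On its complement $H\ge1$. Hence
\[
 Q(h)^2\le C^h\,t^{-1/3}\big(1+t^2Q(h)^2\big).
\]
Choosing $t$ with $C^ht^{5/3}=\frac12$, we obtain $Q(h)\le C^h$ with a new constant.

Next, let $N(k,h)$ be the supremum of $|\<v',Y(u,1)v\>|$ over unit vectors $u\in F^k$ and $v,v'\in F^h$.
We have just shown that $N(k,h)\le C^{k+h}$. Suppose that
\begin{equation}\label{eq:N}
 N(k,h)\le C_s^k\,e^{sh}\qquad\text{for all }k,h\ge1 .
\end{equation}
For small $t>0$, $\|e^{-tH}Y(u,1)v\|^2$ is a four-point function with $e^{-tH}v$ at $0$ and $\infty$ and $u$ at $e^{\pm t}$.
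We apply \eqref{eq:OPE} to the last two insertions in $B(\cosh t,2\sinh t)$.
By the bound on $Q$, the component with $j-1\le H<j$ has norm at most $C_t^k(2\sinh t)^{j-1}$.
Since $1\le\cosh t\le e^t$, a dilation shows that it contributes at most its norm times $N(j,h)$.
The sum over $j$ converges for small $t$, and we get \eqref{eq:N} with $s/2+t$ in place of $s$.
By iteration \eqref{eq:N} holds for every $s>0$. Decomposing into unit intervals of $H$, we conclude that
$\|e^{-sH}Y(u,1)e^{-sH}\|\le C_s^k$ for every $s>0$.

Finally, the points of $X$ can be separated one at a time by nested circles.
Then $A_r(X)$ is a product of unitaries, contractions $e^{-sH}$ and $n$ operators of the type just bounded.
The same circles serve for nearby configurations, so the bound is uniform.
The bound on $S(X)$ follows by moving $X$ into an annulus and taking the vacuum expectation.
\end{proof}

\paragraph{(c) Rings.}
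Fix a large absolute constant $\Gamma$. A \textbf{box} of order $M$ is the image of
$\{e^{-\Gamma/M}<|z|<1,\ 0<\arg z<\pi/M\}$ under a rotation and a dilation.
Let $X$ lie in a box $\Box$, which we move to this standard position.
Reflections in the radial sides produce $2M$ copies of $X$, whose product we call $X^\circ$. We define
\[
 \|X\|_\Box=\|A_{e^{-\Gamma/M}}(X^\circ)\|^{1/2M}.
\]
The empty product has norm $1$. A point $x$ is \textbf{well placed} in the box if, in the standard position,
$q=x^M$ satisfies $e^{-2\Gamma/3}<|q|<e^{-\Gamma/3}$ and $\pi/6<\arg q<\pi/3$.

\begin{lemma}\label{lm:ring}
If $x$ is well placed and $v\in F^h$ is a unit vector, then $\|[x+xz/M,v]\|_\Box\le C^h$, with $C$ independent of $M$.
\end{lemma}
\begin{proof}
Let $A$ be the operator of the ring and $v_0\in F$. The vector $(A^*A)^Nv_0$ comes from $v_0$ at the origin and $2N$ rings.
The ring $j$, $0\le j<2N$, consists of the points with $z^M\in\{q_j,\bar q_j\}$,
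where $\arg q_j=\arg q$ and $e^{-\Gamma(j+2/3)}<|q_j|<e^{-\Gamma(j+1/3)}$.
All of them lie in the image of $g_t$. We use Lemma \ref{lm:star} with $t=t_0e^{-2\Gamma N}$, where $t_0<1$ will depend on $M$ only.

Near the points of the rings,
\[
 g_t^{-1}(z)^M=1-\frac t{z^M}\cdot\frac{1-z^M}{1-t+t/z^M}=1-\frac t{z^M}\big(1+O(e^{-\Gamma/3})\big).
\]
So, after applying $g_t^{-1}$ and adding the mirror images in the unit circle,
each ring leaves four points near each $M$-th root of unity $\xi$.
In the coordinate $M(z/\xi-1)$ these are $\pm t/q_j$ and $\pm t/\bar q_j$, up to relative errors $O(e^{-\Gamma/3})$.
For $\Gamma$ large they lie well inside the annulus with radii $te^{\Gamma j}$ and $te^{\Gamma(j+1)}$.
Rescaled to unit size, they and their germs form a compact family independent of $j,N,M$.
By Lemma \ref{lm:fixed}, the $8N$ insertions near $\xi$ define a vector of norm at most $C^{8hN}$ in the disc $B(\xi,t_0/M)$.

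We apply \eqref{eq:OPE} in these $M$ discs. What remains are correlation functions at $0$, $\infty$ and the roots of unity.
The germ at $0$ is $z(t_0+(1-t)z^M)^{-1/M}$, which converges as $N\to\infty$.
By Lemma \ref{lm:fixed}, the expansions converge absolutely if $t_0$ is small enough. Therefore
\[
 \|(A^*A)^Nv_0\|^2\le C'\,t^{-M/6}\,C^{8hMN}
\]
with $C'$ independent of $N$. Now \eqref{eq:specrad} gives $\|A\|\le C^{hM}$.
\end{proof}

\paragraph{(d) Chessboard estimates.}
Divide an annulus into $2M$ boxes $\Box_j$ of order $M$, and let $X_j$ lie in $\Box_j$. We claim that
\begin{equation}\label{eq:chess}
 \Big\|A_{e^{-\Gamma/M}}\Big(\prod_jX_j\Big)\Big\|\le\prod_j\|X_j\|_{\Box_j}.
\end{equation}
The function $S$ is reflection positive for the lines through the radial sides.
The chessboard estimate \cite[Theorem 4.1]{FILS78} therefore gives $|S(\prod Y_j)|\le\prod S(Y_j^\circ)^{1/2M}$
for insertions $Y_j$ in the $2M$ open sectors.
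Let $A$ be the operator in \eqref{eq:chess} and $A_j$ that of $X_j^\circ$.
Take $\psi=\Psi(X')$ with $X'$ off these lines; such vectors span a dense subspace. Then
\[
 \<\psi,(A^*A)^N\psi\>\le\prod_j\<\psi_j,(A_j^*A_j)^N\psi_j\>^{1/2M}
\]
with vectors $\psi_j$ independent of $N$, and \eqref{eq:specrad} proves the claim.

A box $\Box$ of order $M$ splits into four boxes $\Box'$ of order $2M$.
The operator defining $\|X\|_\Box$ is a product of two annulus operators of order $2M$. Thus \eqref{eq:chess} implies
\begin{equation}\label{eq:children}
 \|X\|_\Box\le\prod_{\Box'}\|X\cap\Box'\|_{\Box'}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{pr:uniform}]
We may assume that all $x_i$ lie in $B(1,\frac1{10})$ and that $\|v_i\|=1$.
Take the nested grids of boxes of orders $2^k$, $k\ge1$, shifted by a uniformly random vector in the coordinate $\log z$.
Let $k_i$ be the first $k$ such that the box containing $x_i$ has diameter less than $r_i$ and $x_i$ is well placed in it.
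The binary digits of the position of $x_i$ in the grid are independent and uniform.
The set of well placed points contains a dyadic sub-box of fixed relative size.
Hence the expectation of $k_i$ is at most $\log_2(1/r_i)+C$, and for some shift
\[
 \sum_ih_ik_i\le\sum_ih_i\big(\log_2(1/r_i)+C\big).
\]
The selected boxes contain one point each, so they are disjoint.
The correlation function is the vacuum expectation of a product of annulus operators of order $2$.
By \eqref{eq:chess}, \eqref{eq:children} and Lemma \ref{lm:ring}, it is at most $\prod_i(Cr_i2^{k_i})^{h_i}$.
This proves the proposition.
\end{proof}

Let $X=\prod e_{\alpha_i}(x_i)$ with $\alpha_i\ne0$ lie in $B(o,r/2)$, and let $r_i\le r$ be at most the distance from $x_i$ to the other points.
The squared norm of $\Psi((X-o)/r)$ is a correlation function.
Mapping $\bbD$ to a half-plane and using \eqref{eq:coord} and Proposition \ref{pr:uniform}, we obtain
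\begin{equation}\label{eq:cbound}
 |c_\alpha(X,o)|\le r^{\Delta_\alpha}\prod_i(C_1/r_i)^{\Delta_{\alpha_i}}.
\end{equation}
We take $C_1$ larger than the constant of Proposition \ref{pr:uniform}.

\subsection{The renormalization group map}\label{rg}

\paragraph{(a) Polymers.}
Fix points $y_1,\dots,y_n$, which will be rescaled together with everything else.
A \textbf{polymer} $X$ consists of
\begin{itemize}
\item a finite nonempty set of points called \textbf{markers};
\item a possibly empty product of insertions $e_{\alpha_i}(x_i)$, $\alpha_i\ne0$, each within distance $\frac14$ of a marker;
\item a \textbf{type} $I\subset\{1,\dots,n\}$.
\end{itemize}
Its size $\tau(X)$ is the length of the shortest connected set containing the markers and the points $y_i$, $i\in I$.
Its weight is
\[
 w(X)=\prod_i(C_1/r_i)^{\Delta_{\alpha_i}},\qquad r_i=\min\big(\tfrac12,\ \min_{j\ne i}|x_i-x_j|\big).
\]
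Two polymers are \textbf{compatible} if their sets of markers are at distance more than $1$.
For pairwise compatible polymers, and for $o$ a marker of $X$ or a point $y_i$ with $i\in I$, Section \ref{uniform} gives
\begin{equation}\label{eq:polybounds}
 |S(X_1\cdots X_m)|\le\prod_jw(X_j),\qquad |c_\alpha(X,o)|\le(2\tau(X)+1)^{\Delta_\alpha}w(X).
\end{equation}

An \textbf{activity} is a locally finite complex measure $K$ on polymers.
We write it as $\sum_It^IK^I$, where $K^I$ has type $I$, $t^I=\prod_{i\in I}t_i$ and $t_i^2=0$. For each type we use the norms
\[
 \|K\|=\sup_{z\in\bbC}\int_{X\text{ has a marker in }B(z,1)}w\,e^{\tau}\,d|K|,
 \qquad \|K\|_j=\int w\,e^{j\tau}\,d|K|\quad(j=1,2).
\]
Note that $\|K\|\le\|K\|_1$. If all $\|K^I\|_1$ are finite, the partition function
\[
 Z(K)=\sum_{m\ge0}\frac1{m!}\int_{\text{compatible}}S(X_1\cdots X_m)\,K(dX_1)\cdots K(dX_m)
\]
converges absolutely. Similarities act on activities through their action on insertions,
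the scalar factors being absorbed in the measure. Reflections act anti-linearly.

\paragraph{(b) One step.}
Let $\delta$ be a small absolute constant and $\La\ge1/\delta$.
A polymer is \textbf{small} if $\tau\le\delta\La$ and \textbf{large} otherwise.
The \textbf{centre} $o$ of a polymer of type $I\ne\emptyset$ is $y_{\min I}$.
For type $\emptyset$ it is a uniformly random marker, and all formulas are averaged over this choice.
The \textbf{new markers} of a small polymer consist of its centre alone. Those of a large polymer are its markers.

Put $E(K)=\int_{\text{small}}S(X)K(dX)$. We regard $e^{-E(K)}$ as the partition function of an ideal gas of \textbf{ghosts}.
A ghost is a small polymer $X$ with the measure $-S(X)K(dX)$, deprived of its insertions and declared compatible with everything.
Two polymers or ghosts are \textbf{linked} if their new markers are at distance at most $\La$.
We define $\cR=\cL+\cN$ by the following two operations, each followed by the dilation $x\mapsto x/\La$.
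\begin{itemize}
\item The linear map $\cL$ keeps large polymers. It replaces a small polymer by $\sum_{\alpha\ne0}c_\alpha(X,o)e_\alpha(o)$,
with the single marker $o$ and the same type.
\item $\cN(K)=\sum_{m\ge2}\cN_m(K,\dots,K)$. Here $m!\,\cN_m$ is the integral over $m$-tuples of pairwise compatible polymers and ghosts
which are connected by links. Such a tuple gives one polymer, by taking the unions of the new markers, of the insertions and of the types.
\end{itemize}
The insertions of a small polymer are within $2\delta\La\le\La/4$ of its centre, so the results are polymers.
The map $\cR$ commutes with Euclidean motions and reflections.

\begin{lemma}\label{lm:RG}
For $\delta$ small enough, the following holds with $C$ independent of $\La$.
\begin{enumerate}
\item $\|\cL K\|_2\le C\La^{\eta-2}\|K\|_1$, and $\|\cL K\|\le C\La^\eta\|K\|$ for type $\emptyset$.
The latter improves to $C\La^{\eta-1}\|K\|$ if each polymer of $K$ has a marker within distance $2$ of a fixed union of three lines or circles.
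\item $\|\cN_m(K_1,\dots,K_m)\|\le C_\La^m\prod\|K_j\|$ and
$\|\cN_m(K_1,\dots,K_m)\|_2\le C_\La^m\|K_1\|_1\prod_{j\ge2}\|K_j\|$.
\item If $\|K^\emptyset\|$ is small and all $\|K^I\|_1$ are finite, then $Z(K)=e^{E(K)}Z(\cR K)$.
\item Suppose that two activities agree on the polymers all of whose markers are at distance more than $1$ from a set $D$.
Then their images under $\cR$ have the same property with respect to $D/\La$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The dilation, with its scalar factors, does not increase the weight, and it divides the size by $\La$.
Let $1\le\Delta'\le5$. A large polymer therefore contributes to $\|\cL K\|_2$ at most
\begin{equation}\label{eq:gain}
 C\La^{-\Delta'}e^{\tau/2}w(X).
\end{equation}
By \eqref{eq:polybounds}, the terms of a small polymer with $\Delta_\alpha\ge\Delta'$ contribute at most
$Cw(X)\sum_\alpha(2C_1(2\tau+1)/\La)^{\Delta_\alpha}$.
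For small $\delta$ this sum converges by (F2), and it is again bounded by \eqref{eq:gain}.
Taking $\Delta'=\Delta$ gives the first bound.
For the second, cover a disc of radius $\La$ by $C\La^2$ unit discs.
For the third, polymers with $\tau\le j$ need only $C(\La+j)$ unit discs, and we sum over $j$ with the spare factor $e^{-j/2}$.

2. Before the dilation, a union has weight at most $\prod w(X_j)$, where for a ghost we use $|S(X)|\le w(X)$.
Its size is at most $\sum\tau(X_j)+m\La$.
We bound the indicator of connectedness by a sum over spanning trees and integrate from the leaves.
The root is $X_1$ for the second bound. For the first it is a member with a new marker in the given disc.
A polymer linked to $X$ has a marker in one of $C_\La(1+\tau(X))$ unit discs.
A vertex of degree $d_j$ thus receives a factor $(C_\La(1+\tau))^{d_j}\le d_j!\,C_\La^{d_j}e^{\tau/2}$, with a new constant,
and the norm absorbs $e^{\tau/2+2\tau/\La}$.
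By Cayley's formula, the sum of $\prod d_j!$ over all trees is at most $m!\,C^m$.

3. Expand $Z(K)e^{-E(K)}$ as a gas of polymers and ghosts, and group them into components connected by links.
Members of different components are automatically compatible, as their markers are at distance more than $(1-2\delta)\La$.
Components with at least two members give $\cN(K)$.
To a small polymer which is a component by itself we can apply \eqref{eq:OPE},
since all other insertions are at distance more than $3\La/4$ from its centre.
Its vacuum term cancels the ghost which is a component by itself, and what is left is $\cL K$.
All sums converge absolutely by 1 and 2.

4. Every marker of a member is within $\delta\La$ of one of its new markers.
\end{proof}

\paragraph{(c) The leading directions.}
Let $\{v\}_x$ be the activity with the single marker $x$ and the insertion $v(x)$, and put $\iota=\int\{\phi\}_x\,d^2x$.
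Let $K$ be of type $\emptyset$ and invariant under Euclidean motions and reflections.
Placing the coefficient of $\phi$ in the OPE of each polymer at its centre, we obtain a multiple $-g(K)\,d^2x$ of the Lebesgue measure.
The number $g(K)$ is real and $|g(K)|\le C\|K\|$. We write
\[
 K=-g(K)\,\iota+K^\perp.
\]
Similarly, let $v$ be one of the vectors in (F3), and let $P$ have type $\{i\}$ and the same spin as $v$ under rotations about $y_i$.
Let $\zeta(P)$ be the integral of the coefficient of $v$ in the OPE at $y_i$. We write $P=\zeta(P)\{v\}+P^\perp$.

The map $\cL$ respects both decompositions. It multiplies $\iota$ by $\La^\eta$ and $\{v\}$ by $\La^{-\Delta_v}$. Moreover
\begin{equation}\label{eq:perp}
 \|\cL K^\perp\|\le C\La^{\eta-1}\|K^\perp\|,\qquad \La^{\Delta_v}\|\cL P^\perp\|_1\le C\La^{-1}\|P^\perp\|_1.
\end{equation}
Indeed, by covariance only the $e_\alpha$ of the given spin survive the integration over small polymers.
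The total coefficient of the lowest one is minus that of the large polymers, which is $O(e^{-\delta\La/2})$ times the norm.
For the others we use (F3) and \eqref{eq:gain}.

We now fix $\La$ so large that, for $\eta\le\frac18$, the factors $C\La^{\eta-1}$ and $C\La^{-1}$ above are at most $\frac18$ and
\[
 C\La^{\eta-2}\le\gamma/2,\qquad\gamma:=\La^{-7/4}.
\]
From now on constants may depend on $\La$, and $\eta$ is small compared with all of them.

\subsection{The trajectory}\label{traj}
Put $\ell_k=\La^k$, $k\in\bbZ$. In units of $\ep$, the series \eqref{eq:series} is a coefficient of $Z(K+\sum t_iP^i)$, where
\begin{equation}\label{eq:initial}
 K=-\la\ep^\eta\,\iota|_{\Omega/\ep},\qquad P^i=\ep^{-\Delta_{v_i}}\{v_i\}_{y_i/\ep}.
\end{equation}
We make a first step with a factor in $[\La,\La^2)$ in place of $\La$, so as to arrive at one of the scales $\ell_k$, and then iterate $\cR$.
An index $k$ means that lengths are measured in units of $\ell_k$.
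In this section $\Omega=\bbC$ and $\ep$ is small. We denote the resulting activities of types $\emptyset$ and $\{i\}$ by $K^\ep_k$ and $P^\ep_k$.
We also put
\[
 \mu=\La^\eta,\qquad\kappa=\mu-1,\qquad g_\circ=\frac\eta{\pi b},\qquad u=g/g_\circ .
\]
By (F1), both $\kappa$ and $g_\circ$ are comparable to $\eta$.

\begin{lemma}\label{lm:bulk}
We have $\|K^\ep_k\|\le C\eta$, and $K_k=\lim_{\ep\to0}K^\ep_k$ exists for every $k$. The couplings $g_k=g(K_k)$ satisfy $0<u_k\le2$,
\begin{equation}\label{eq:u}
 u_{k+1}=u_k+\kappa u_k(1-u_k)+O(\eta^2u_k^2),
\end{equation}
and $g_k/\la\ell_k^\eta\to1$ as $k\to-\infty$. As $k\to\infty$, $K_k$ converges exponentially fast to a fixed point $K_*$ of $\cR$.
It does not depend on $\la$ and has $u_*=1+O(\eta)$.
\end{lemma}
\begin{proof}
Let $\cU$ be the set of invariant activities with $0<u\le2$ and $\|K^\perp\|\le C_2g^2$.
There are no ghosts for $\iota$, so
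\[
 g(\cN_2(\iota,\iota))=-\frac\mu2\int_{1<|x|\le\La}b\,|x|^{-\Delta}\,d^2x=-\mu\kappa/g_\circ .
\]
For $K\in\cU$, marking quantities of $\cR K$ by a prime, Lemma \ref{lm:RG} and \eqref{eq:perp} give
\[
 g'=\mu g-\mu\kappa ug+O(g^3),\qquad\|K'^\perp\|\le\tfrac18\|K^\perp\|+Cg^2 .
\]
Hence $\cU$ is preserved for a suitable $C_2$, and \eqref{eq:u} holds. Also $g'\le\mu g$ and $g'=\mu g(1+O(g))$.
The first step from \eqref{eq:initial} lands in $\cU$.

For $K,\tilde K\in\cU$, let $\bar g$ be the larger coupling and write $\mathrm d$ for differences. The same expansions give
\begin{align*}
 |\mathrm dg'|&\le\big(\mu-\kappa(u+\tilde u)+C\bar g^2\big)|\mathrm dg|+C\bar g\|\mathrm dK^\perp\|,\\
 \|\mathrm dK'^\perp\|&\le\tfrac14\|\mathrm dK^\perp\|+C\bar g|\mathrm dg| .
\end{align*}
Thus $D=|\mathrm dg|+4C\bar g\|\mathrm dK^\perp\|$ satisfies
\begin{equation}\label{eq:D}
 D'\le\big(\mu-0.9\,\kappa(u+\tilde u)\big)D.
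\end{equation}

Take two cutoffs $\tilde\ep<\ep$, and allow the constants in this paragraph to depend on $p$, $\la$ and a fixed $k_2$.
Just above the scale $\ep$, both couplings are $\la\ell_k^\eta(1+O(\ep^\eta))$, so $D=O(\ep^{2\eta})$.
By \eqref{eq:D}, $D=O(\ep^\eta\ell_k^\eta)$ at later scales. Hence
\begin{equation}\label{eq:Cauchy}
 \|K^\ep_k-K^{\tilde\ep}_k\|=O(\ep^\eta)\qquad\text{uniformly for }k\le k_2 .
\end{equation}
This proves the convergence and the behaviour as $k\to-\infty$.

By \eqref{eq:u}, $u_k$ eventually stays in $[0.9,1.1]$. There the factor in \eqref{eq:D} is at most $1-\kappa/2$.
Comparing a trajectory with its own shift, and with any other trajectory, gives the last statement.
\end{proof}

\begin{lemma}\label{lm:point}
For $v\in\Upsilon$, the limit $P_k=\lim_{\ep\to0}P^\ep_k$ exists, and
\begin{equation}\label{eq:zeta}
 P_k=\ell_k^{-\Delta_v}\zeta^v_k\big(\{v\}+O(g_k)\big),\qquad
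 \zeta^v_{k+1}/\zeta^v_k=1-m_v\kappa u_k+O(\eta^2u_k^2).
\end{equation}
Here $m_\phi=2$, $m_T=m_{\bar T}=0$, $\zeta^v_k>0$, and $\zeta^v_k\to1$ as $k\to-\infty$.
There are $\Delta^*_v$ and $P_*$, independent of $\la$, and $A_v(\la)>0$ such that $\ell_k^{\Delta^*_v}P_k\to A_v(\la)P_*$ as $k\to\infty$.
We have $\Delta^*_\phi=2+\eta+O(\eta^2)$ and $\Delta^*_T,\Delta^*_{\bar T}=2+O(\eta^2)$.
\end{lemma}
\begin{proof}
The recursion for $\hat P_k=\ell_k^{\Delta_v}P_k$ is linear. With $\zeta=\zeta(\hat P)$, Lemma \ref{lm:RG} and \eqref{eq:perp} give
\begin{equation}\label{eq:linear}
 |\zeta'-\zeta|\le Cg\|\hat P\|_1,\qquad\|\hat P'^\perp\|_1\le\tfrac18\|\hat P^\perp\|_1+Cg\|\hat P\|_1 .
\end{equation}
So a cone $\|\hat P^\perp\|_1\le C_3g|\zeta|$ is preserved. Inside it, the only contribution to $\zeta'/\zeta-1$ which is not $O(g^2)$
comes from the pair $v(0)\phi(x)$ with $1<|x|\le\La$.
For $v=\phi$ it is $-g\int b|x|^{-\Delta}d^2x=-2\kappa u$.
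For $v=T,\bar T$ it vanishes, because $\phi$ does not occur in the vacuum module.
By reflection symmetry $\zeta$ is real. This proves \eqref{eq:zeta} for every cutoff.

By \eqref{eq:linear}, the norm $|\zeta|+\|\hat P^\perp\|_1$ grows at most by a factor $1+Cg_k$ per step, and $\sum_{k\le k_2}g_k$ is bounded uniformly in $\ep$.
For two cutoffs, the $\hat P$ differ by $O(\ep^\eta)$ just above the scale $\ep$.
By \eqref{eq:Cauchy} they differ by $O(\ep^\eta\log\ep^{-1})$ at the scale $\ell_{k_2}$. This gives the convergence.

On the cone, the map $\hat P^\perp/\zeta\mapsto\hat P'^\perp/\zeta'$ is a contraction by a factor $\frac12$, and it is Lipschitz in $K$.
Since $K_k\to K_*$ exponentially fast, so do $\hat P_k/\zeta_k$ and $\zeta_{k+1}/\zeta_k$, with limits independent of $\la$.
We define $\Delta^*_v$ by writing the second limit as $\La^{\Delta_v-\Delta^*_v}$. Its value follows from \eqref{eq:zeta} and $u_*=1+O(\eta)$.
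\end{proof}

Until Section \ref{IR}, the symbols $\Delta^*_v$ have the meaning given in this lemma.

\subsection{Removal of the cutoffs}\label{cutoffs}

\paragraph{(a) Several insertions.}
Let $n\ge2$, $[n]=\{1,\dots,n\}$ and $\rho=\min(1,\min_{i\ne j}|y_i-y_j|)$. Put $\omega_k=\max(\ell_k^{-4},\ell_k^{-1})$.
By \textbf{data} we mean sequences $K_k$ of type $\emptyset$ and $P^i_k$ of type $\{i\}$ with
\[
 \|K_k\|\le C\eta,\qquad\|P^i_k\|_1\le B\omega_k
\]
for some $B\ge1$. For $|I|\ge2$ we define $P^I_{k+1}$ as the type $I$ part of $\cR(K_k+\sum_Jt^JP^J_k)$,
starting from zero at the cutoff scale, below which the data are zero. We set
\begin{equation}\label{eq:ST}
 S^{\mathrm T}=\sum_kE\big(P^{[n]}_k\big).
\end{equation}
Data without a cutoff are treated as limits of their truncations, which converge by part 2 of the next lemma.

\begin{lemma}\label{lm:several}
\begin{enumerate}
\item The norms $\|P^{[n]}_k\|_1$ are bounded by a sequence depending only on $n,B,\rho$, whose sum is at most $(Cn^5B\rho^{-4})^n$.
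If $\max|y_i-y_j|\to\infty$ with $\rho$ bounded below, then $S^{\mathrm T}\to0$.
\item For two sets of data, put $\mathrm d_k=\|K_k-\tilde K_k\|+\max_i\|P^i_k-\tilde P^i_k\|_1/\omega_k$. Then
$|S^{\mathrm T}-\tilde S^{\mathrm T}|\le C_{n,B,\rho}\sum_k\La^{-|k|}\mathrm d_k$.
\item Suppose that $\|P^i_k\|_1\le B\ell_k^{-\Delta_i}$ with $\frac74\le\Delta_i\le3$.
Let a nonempty proper subset $J$ of the points shrink homothetically by a factor $r\to0$ to a point different from the others.
Then $S^{\mathrm T}=O(r^{7/4-\sum_J\Delta_i})$, locally uniformly in the shape.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $M_k=\sum_{J\ne\emptyset}t^J\|P^J_k\|_1$. By Lemma \ref{lm:RG}, $\|P^I_{k+1}\|_2$ is at most the coefficient of $t^I$ in
$\gamma M_k+\sum_{j\ge2}(CM_k)^j$. For $|I|\ge2$, a connected set containing the $y_i$, $i\in I$, has length
$\tau_I\ge|I|\rho/2$. Hence
\begin{equation}\label{eq:majorant}
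 \|P^I_{k+1}\|_1\le e^{-\tau_I/\ell_{k+1}}\,[t^I]\Big(\gamma M_k+\sum_{j\ge2}(CM_k)^j\Big).
\end{equation}

1. Take a small constant $\vartheta$, and $k_0$ with $\ell_{k_0}$ comparable to a small multiple of $\rho$.
Put $s_k=\vartheta\min(\ell_k,\ell_{k_0})^4/nB$ and $W_k=\sum_{|I|\ge2}s_k^{|I|}\|P^I_k\|_1$.
The corresponding sum over $|I|=1$ is at most $\vartheta\min(1,\ell_{k_0}/\ell_k)$.
For $k<k_0$ we have $\La^4e^{-\rho/2\ell_{k+1}}\le e^{-\rho/4\ell_{k+1}}$.
By induction, \eqref{eq:majorant} gives $W_k\le\vartheta e^{-\rho/2\ell_k}$ for $k\le k_0$
and $W_k\le\vartheta\ell_{k_0}/\ell_k$ for $k\ge k_0$.
Summing $W_k/s_k^n$ gives the bound. The last statement follows by dominated convergence,
as $\tau_{[n]}\to\infty$ in \eqref{eq:majorant}.

2. Put $\bar\omega_k=\max(\ell_k^{-4n},\ell_k^{-1})$, and let $\mathrm d^I_k=\|P^I_k-\tilde P^I_k\|_1$.
By multilinearity and part 1,
\[
 \mathrm d^I_{k+1}\le\gamma\,\mathrm d^I_k+C_{n,B,\rho}\,e^{-\rho/\ell_{k+1}}\bar\omega_k
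 \Big(\mathrm d_k+\sum_{J\subsetneq I,\,|J|\ge2}\mathrm d^J_k\Big).
\]
Since $e^{-\rho/\ell_{k+1}}\bar\omega_k\le C_{n,\rho}\La^{-|k|}$, we can sum over $k$ and use induction on $|I|$.

3. For $J'\subset J$ we apply \eqref{eq:majorant} in units of $r$. The nonlinear terms decay at least like $\ell_k^{-7/2}$, faster than $\gamma^k$.
By induction on $|J'|$ we get $\|P^{J'}_k\|_1\le Cr^{-\sum_{J'}\Delta_i}(r/\ell_k)^{7/4}$ for $\ell_k\ge r$.
Together with the bounds below the scale $r$, this gives $\|P^{J'}_k\|_1\le Cr^{7/4-\sum_{J'}\Delta_i}\omega_k$ for all $k$.
For the types $I\not\subset J$ with $|I|\ge2$, the length $\tau_I$ stays bounded below.
Induction on $|I|$ in \eqref{eq:majorant} then bounds $\sum_k\|P^I_k\|_1$ by $Cr^{7/4-\sum_{I\cap J}\Delta_i}$ whenever $I$ meets $J$.
Indeed, splitting $I\cap J$ into several blocks only gives further factors $r^{7/4}$.
\end{proof}

The first step from the cutoff has a different size. This changes nothing in part 1,
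and it adds to part 2 an error $O(\ep^{-4n}e^{-\rho/\La^2\ep})$.
In particular, if data converge for each $k$ with a common bound $B$, then $S^{\mathrm T}$ converges.

We define $S^\la$ by declaring its one-point functions to be zero,
and its truncated functions to be \eqref{eq:ST} for the data of Lemmas \ref{lm:bulk} and \ref{lm:point}.
These are indeed data, by \eqref{eq:zeta} for $k\le0$ and by $\|P_{k+1}\|_1\le\gamma\|P_k\|_1$ for $k\ge0$.
Here $B$ may depend on $p$ and on an upper bound for $\la$.

\paragraph{(b) The volume and the strip.}
Let $\Sigma_\ep$ be the strip $|\mathrm{Re}\,x|\le\ep$. We will need it for reflection positivity.

\begin{proposition}\label{pr:limit}
Let $\Omega=B(0,R)$ or $\Omega=B(0,R)\setminus\Sigma_\ep$. For small $\ep$ we have $Z_{\ep,\Omega}(1)\ne0$, and
$S_{\ep,\Omega}\to S^\la$ locally uniformly as $(\ep,R)\to(0,\infty)$.
In the second case the points are required to lie off the imaginary axis.
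\end{proposition}
\begin{proof}
Let $K^\Omega_k$ and $P^{\Omega,I}_k$ be the activities obtained from \eqref{eq:initial}. We also allow $R=\infty$.
All markers of $K_k^\Omega$ lie in $\Omega/\ell_k$.
By Lemma \ref{lm:RG}(4), $K^\Omega_k$ is a restriction of $K^\ep_k$ plus an activity $D_k$
whose polymers have a marker within distance $1$ of the boundary of $\Omega/\ell_k$. By Lemma \ref{lm:RG}(1,2),
\[
 \|D_{k+1}\|\le C\eta+\tfrac18\|D_k\|+C(\eta+\|D_k\|)^2 .
\]
Hence $\|K^\Omega_k\|\le C\eta$ for all $k$.

Let $d$ be the distance from the $y_i$ to the complement of $\Omega$.
By Lemma \ref{lm:RG}(4), $P^{\Omega,i}_k-P^{\ep,i}_k$ is carried by polymers with $\tau\ge d/\ell_k-1$. Therefore
\begin{equation}\label{eq:far}
 \|P^{\Omega,i}_{k+1}-P^{\ep,i}_{k+1}\|_1\le Ce^{-d/\ell_{k+1}}\big(\|P^{\Omega,i}_k\|_1+\|P^{\ep,i}_k\|_1\big).
\end{equation}
By induction, $\|P^{\Omega,i}_k\|_1$ is bounded by a multiple of $\ell_k^{-2}$ at small scales. At all scales it contracts by $\gamma$.
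So we have data, with $B$ independent of $\ep$ and $R$.

For $R<\infty$ and $\ell_k>R$ we have $\|K^\Omega_k\|_1\le\|K^\Omega_k\|$, and this norm decays geometrically.
So do the norms of the other types. Hence the partition function at the scale $\ell_k$ tends to $1$ as $k\to\infty$.
By Lemma \ref{lm:RG}(3), the logarithm of the initial partition function is the sum of all the terms $E$.
Thus $Z_{\ep,\Omega}(1)\ne0$, and the truncated functions of $S_{\ep,\Omega}$ are given by \eqref{eq:ST}.

The argument for \eqref{eq:far} applies to every type and shows that $P^{\Omega,I}_k$ converges to its value for $R=\infty$,
for each $k$ and uniformly in $\ep$. By Lemma \ref{lm:several}(1) we may therefore set $R=\infty$.
For $\Omega=\bbC$ the data converge as $\ep\to0$ by Section \ref{traj}, and we are done.

For $\Omega=\bbC\setminus\Sigma_\ep$, each polymer of $K^\Omega_k-K^\ep_k$ has a marker within distance $2$ of the imaginary axis.
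By Lemma \ref{lm:RG}(1,2), this difference is at least halved in each step. So it tends to $0$ for fixed $k$ as $\ep\to0$.
The difference $P^{\Omega,i}_{k_1}-P^{\ep,i}_{k_1}$ is uniformly small for very negative $k_1$, by \eqref{eq:far}.
It is not amplified in the following steps, up to errors which vanish with $\ep$.
Hence the data have the same limit as for $\Omega=\bbC$.
\end{proof}

\subsection{The OS axioms and the two scaling limits}\label{OS}

\paragraph{(a) The OS axioms.}
By Proposition \ref{pr:limit}, $S^\la$ is continuous and symmetric. It is Euclidean covariant because \eqref{eq:ST} is.

For $\Omega=B(0,R)\setminus\Sigma_\ep$, the hard core does not couple the two half-planes.
So $Z_{\ep,\Omega}(\sigma X'\cdot X)$, with $\sigma(x)=-\bar x$, is the scalar product of two vectors in the sense of Proposition \ref{pr:basic}.
These are the integrals over the right half-plane attached to $X'$ and $X$.
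Hence $Z_{\ep,\Omega}$ is reflection positive and $Z_{\ep,\Omega}(1)>0$.
Subtracting the one-point functions preserves this property, and so does the limit.

Summing over partitions in Lemma \ref{lm:several}(1) gives
\[
 |S^\la(v_1(y_1)\cdots v_n(y_n))|\le n!\,(Cn^5B\rho^{-4})^n.
\]
If $f$ vanishes to infinite order at coinciding points, Taylor's formula gives
$|f(y)|\le C^n\rho^{4n}(1+|y|)^{-2n-1}|f|_{4n}$. Linear growth follows.
The same bound allows dominated convergence, which extends reflection positivity to the test functions of the axioms
and deduces clustering from Lemma \ref{lm:several}(1). This proves Theorem \ref{th:main}(1).

\paragraph{(b) Short distances.}
Rescaling the cutoffs gives
\begin{equation}\label{eq:scaling}
 r^{\sum\Delta_{v_i}}S^\la\Big(\prod v_i(ry_i)\Big)=S^{r^\eta\la}\Big(\prod v_i(y_i)\Big).
\end{equation}
As $\la\to0$, the data converge for each $k$ to $K_k=0$, $P_k=\ell_k^{-\Delta_v}\{v\}$.
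These are the data of $\la=0$, whose correlation functions are $S$. This proves Theorem \ref{th:main}(2).

We also need a version which is uniform in $p$.
In units of $\ell_k$ and after division by $\zeta^v_k$, the data differ from those of $\la=0$ by $\mathrm d_j=O(\eta)$, by \eqref{eq:zeta}.
Lemma \ref{lm:several}(2) thus gives, for $v,v'\in\Upsilon$ and $\ell_k\le|x|\le\ell_{k+1}$,
\begin{equation}\label{eq:twopoint}
 S^\la(v(x)v'(0))=\zeta^v_k\zeta^{v'}_k\Big(S(v(x)v'(0))+O(\eta)|x|^{-\Delta_v-\Delta_{v'}}\Big).
\end{equation}

\paragraph{(c) Long distances.}
By Lemmas \ref{lm:bulk} and \ref{lm:point}, the data $K_{k+j}$, $\ell_j^{\Delta^*_v}P_{k+j}$ converge as $j\to\infty$
to $K_*$, $A_v(\la)\ell_k^{-\Delta^*_v}P_*$, with a common bound.
So the limit $S^*$ in Theorem \ref{th:main}(3) exists along $r=\ell_j$.
It depends on $\la$ only through the factors $A_v(\la)$, and its two-point functions $S^*(v(x)v(0))$ are nonzero by \eqref{eq:twopoint}.

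By \eqref{eq:scaling}, a dilation by $s>0$ amounts to a change of $\la$. Therefore it multiplies each field $v$ in $S^*$ by a positive number.
The two-point function shows that this number is a continuous character of $s$, and its value at $s=\La$ is $\La^{-\Delta^*_v}$.
Hence $S^*$ is covariant under all dilations with the dimensions $\Delta^*_v$, and the limit exists for real $r\to\infty$.
The OS axioms for $S^*$ follow as in (a).

\subsection{The stress-energy tensor}\label{stress}
Identities between fields are understood inside all correlation functions at distinct points. Put $a=\pi\la\eta/2$.

\paragraph{(a) The conservation law.}

\begin{proposition}\label{pr:conservation}
In $S^\la$ we have $\bar\partial T+a\,\partial\phi=0$ and $\partial\bar T+a\,\bar\partial\phi=0$.
\end{proposition}
\begin{proof}
We prove the first identity; the second is symmetric.
Let $\chi$ be smooth, radial and supported in $B(0,\frac14)$, with $\int\chi=1$, and put $\chi_\ep=\ep^{-2}\chi(\cdot/\ep)$.
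For $\ep\in\La^\bbZ$ we insert
\[
 V_\ep(y)=\int\big(\bar\partial\chi_\ep(x)\,T(y+x)+a\,\partial\chi_\ep(x)\,\phi(y+x)\big)\,d^2x
\]
in the cutoff theory and treat it as a single insertion at $y$. Take $y=0$ and put $g=\la\ep^\eta$. Its initial activity is
\[
 \ep^{-3}\int\Big(\bar\partial\chi(x)\{T\}_x+\frac{\pi\eta g}2\,\partial\chi(x)\{\phi\}_x\Big)d^2x,
\]
which has spin $1$. We compute the first step, omitting the factor $\ep^{-3}$ and the dilation.

The map $\cL$ annihilates the first term, because the OPE of $T(x)$ at $0$ is holomorphic in $x$. So the new activity is $O(g)$.
The second term contributes $-\pi\eta g/2$ to the coefficient of $L_{-1}\phi$.
The only other contribution of order $g$ comes from the pairs $T(x)\phi(x')$ with $|x-x'|>1$ and $|x'|\le\La$.
The coefficient of $L_{-1}\phi$ in their OPE at $0$ is
\[
 \frac\Delta2\,\frac{x'}{(x-x')^2}+\frac1{x-x'}=\frac\Delta2\,\frac x{(x-x')^2}+\frac\eta2\,\frac1{x-x'} .
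\]
Its integral over $x'$ is $\pi\eta\bar x/2$. Multiplying by $-g\,\bar\partial\chi(x)$ and integrating gives $+\pi\eta g/2$.
The two contributions cancel.

We now use \eqref{eq:linear}, which holds also for $v=L_{-1}\phi$.
After the first step, $\hat P=\ell_k^{1+\Delta}P$ satisfies $\|\hat P\|_1=O(1)$ and $\zeta=O(\ep^\eta)$, with constants depending on $p$ and $\la$.
After $j$ further steps the coupling is at most $C\mu^jg$, where $\mu<\frac32$, and the sum of the couplings up to any fixed scale is bounded.
Gronwall's inequality gives $\zeta=O(\ep^\eta)$ and $\|\hat P^\perp\|_1=O(2^{-j}+\ep^\eta)$ up to that scale.
So we have data which tend to zero for each $k$.

By Lemma \ref{lm:several}, all truncated functions containing $V_\ep(y)$ and at least one other field tend to zero, locally uniformly.
Here we let $R\to\infty$ first. Integrating against a test function of $y$ and using Proposition \ref{pr:limit} proves the identity.
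\end{proof}

\paragraph{(b) The central charge.}

\begin{proposition}\label{pr:c}
We have $\Delta^*_T=\Delta^*_{\bar T}=2$ and $S^*(T(x)T(0))=c_*/2x^4$, and likewise for $\bar T$ with the same $c_*$. As $p\to\infty$,
\[
 c_p-c_*=\frac{12}{p^3}\,(1+o(1)).
\]
\end{proposition}
\begin{proof}
We follow \cite{Zam86,Car88}. The functions
\[
 f_1=x^4S^\la(T(x)T(0)),\quad f_2=ax^3\bar x\,S^\la(T(x)\phi(0)),\quad f_3=a^2|x|^4S^\la(\phi(x)\phi(0))
\]
depend only on $\log|x|^2$. Proposition \ref{pr:conservation} gives
$\dot f_1+\dot f_2=3f_2$ and $\dot f_2+\dot f_3=f_2+2f_3$.
Hence $\mathcal C=2f_1-4f_2-6f_3$ satisfies $\dot{\mathcal C}=-12f_3$.
By Theorem \ref{th:main}(2), $\mathcal C\to c_p$ as $x\to0$.

Put $\beta_k=\la\ell_k^\eta\zeta^\phi_k/g_\circ$. By \eqref{eq:twopoint}, the total decrease of $\mathcal C$ is
\[
 c_p-c_*:=12\int f_3\,d\log|x|^2=6\pi^2\eta\,g_\circ^2\,(1+O(\eta))\ \kappa\sum_k\beta_k^2 .
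\]
By \eqref{eq:u} and \eqref{eq:zeta},
\[
 \beta_k=u_k\exp\Big(-(1+O(\eta))\,\kappa\sum_{j<k}u_j\Big).
\]
Shift the index so that $u_0=\frac12+O(\eta)$, and put $s=\kappa k$.
Then \eqref{eq:u} is an Euler scheme for $\dot u=u(1-u)$, so $u_k\to u(s)=e^s/(1+e^s)$ locally uniformly as $p\to\infty$.
It also gives $u_k\le e^{s/3}$ for $s\le0$ and $u_k\ge\frac13$ for $s\ge0$.
Thus $\beta_k\to u(1-u)$ and $\beta_k\le Ce^{-|s|/4}$. By dominated convergence,
\[
 \kappa\sum_k\beta_k^2\to\int u^2(1-u)^2\,ds=\frac16 .
\]
So $c_p-c_*=(1+o(1))\,\eta^3/b^2$, and (F1) gives the stated value. In particular $c_*>0$.

As $k\to\infty$ we have $\beta_k\to0$. By \eqref{eq:twopoint}, on $\ell_k\le|x|\le\ell_{k+1}$ the functions $f_1,f_2,f_3$ are
$\frac12c_p(\zeta^T_k)^2(1+O(\eta))$, $O(\zeta^T_k\beta_k)$ and $O(\beta_k^2)$.
Since $\mathcal C\to c_*>0$, the sequence $\zeta^T_k$ is bounded above and below.
This forces $\Delta^*_T=2$. Then $f_2,f_3\to0$ and $f_1\to c_*/2$.
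For $\bar T$ we obtain the same integral of $f_3$.
\end{proof}

\paragraph{(c) The generator of translations.}
We use fields obtained from $\Upsilon$ by differentiation and by integration over a small contour around another insertion,
whenever the result does not depend on the contour.
Their correlation functions are real analytic and reflection positive.
For such a field $V$ of spin $s$, the reflected field $\sigma V$ also has spin $s$.
Let $G_V(x)$ be the correlation function of $V(x)$ and $(\sigma V)(0)$. Then $G_V(x)=x^{-2s}f(|x|^2)$.

\begin{lemma}\label{lm:null}
In $S^\la$ or $S^*$, each of the following conditions implies $V=0$.
Limits and bounds are meant in the sense of distributions on $\bbC\setminus\{0\}$.
\begin{enumerate}
\item $G_V=0$.
\item $r^{2s}G_V(r\,\cdot)$ is bounded as $r\to\infty$ and tends to $0$ as $r\to0$.
\item $\partial V=0$, $s\ge-1$, and $r^4G_V(r\,\cdot)$ is bounded as $r\to\infty$.
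\end{enumerate}
\end{lemma}
\begin{proof}
In case 1, the Schwarz inequality shows that a correlation function vanishes when $V$ is separated from the other fields by a line.
By analyticity it vanishes everywhere.
In case 2, the kernel $G_V(x+\bar x')$ is positive semi-definite on the right half-plane, and so is $(\bar\partial^2G_V)(x+\bar x')$.
On the diagonal this says $f\ge0$ and $f''\ge0$. Being bounded at infinity, $f$ is non-increasing. Its limit at $0$ is zero, so $f=0$.
In case 3, $G_V$ is a multiple of $\bar x^{2s}$, and the bound forces it to vanish.
\end{proof}

\begin{proposition}\label{pr:Q}
In $S^\la$ we have, for every $v\in\Upsilon$,
\[
 Qv(y):=\frac1{2\pi i}\oint_y\big(T(x)\,dx-a\,\phi(x)\,d\bar x\big)\,v(y)=\partial v(y).
\]
\end{proposition}
\begin{proof}
The one-form is closed by Proposition \ref{pr:conservation}, so $Q$ is well defined and commutes with derivatives.
Put $V_v=Qv-\partial v$. We may scale the contours together with the distance.
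Since all $\Delta^*_v\ge2$, Section \ref{OS}(c) shows that $r^6G_{V_v}(r\,\cdot)$ is bounded as $r\to\infty$.

The field $V_T$ has spin $3$. By Theorem \ref{th:main}(2), $r^6G_{V_T}(r\,\cdot)$ tends as $r\to0$ to the corresponding function of $F$,
which is zero. So $V_T=0$ by Lemma \ref{lm:null}(2).
Next, $a\,\partial V_\phi=-\bar\partial V_T=0$, so $V_\phi=0$ by Lemma \ref{lm:null}(3).
Finally $\partial V_{\bar T}=-a\,\bar\partial V_\phi=0$, and the same lemma gives $V_{\bar T}=0$.
\end{proof}

\subsection{The infrared limit}\label{IR}

\paragraph{(a) The Ward identities.}
Put $h_*=\Delta^*_\phi/2$. Since $\Delta^*_\phi>2=\Delta^*_T$, the terms containing $a\phi$ in
Propositions \ref{pr:conservation} and \ref{pr:Q} disappear in the long-distance limit.
So in $S^*$ the field $T(x)$ is holomorphic, and its residue at $v(y)$ is $\partial v(y)$.

Holomorphy and covariance under rotations and dilations force the two-point functions of $T$ with $\phi$ and with $\bar T$ to vanish.
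Now consider a truncated function of $T(x)$ and at least two other fields.
By Lemma \ref{lm:several}(3) it is $O(|x-y_i|^{7/4-2-\Delta^*_{v_i}})$ near $y_i$, so its poles have order at most $2$.
The same lemma, applied to the set of all other points and combined with dilation covariance, shows that it is $O(|x|^{-15/4})$ at infinity.
Being rational, it is $O(x^{-4})$.
Therefore \eqref{eq:Ward} holds with $c=c_*$, except that the double pole at $v(y)$ has as its coefficient an unknown field
\[
 B_v(y)=\frac1{2\pi i}\oint_y(x-y)\,T(x)\,v(y)\,dx .
\]

For $v=T$ we argue as L\"uscher and Mack \cite{LM76}.
The symmetry of $T(x)T(y)$ under the exchange of $x$ and $y$ gives $\partial B_T=2\partial T$.
So $B_T=2T$ by Lemma \ref{lm:null}(3).

Let $v=\phi$ and $h=h_*$, or $v=\bar T$ and $h=0$. The function $G(y)=S^*(v(y)v(0))$ satisfies $y\,\partial G=-2hG$.
The poles, the residues and the decay in $x$ determine
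\[
 W(x,y):=S^*(T(x)v(y)v(0))=\frac{h\,y^2}{x^2(x-y)^2}\,G(y).
\]
In particular, the correlation function of $B_v$ with $v$ is $hG$.
Next we integrate $z^2S^*(T(z)T(x)v(y)v(0))$ over a large circle in $z$. The result is zero, and the sum of residues gives
\[
 (x^2\partial_x+4x+y^2\partial_y)W+2y\,S^*(T(x)B_v(y)v(0))=0 .
\]
The explicit formula shows that $(x^2\partial_x+4x+y^2\partial_y+2hy)W=0$.
Hence $S^*(T(x)B_v(y)v(0))=hW$, and its double pole at $x=0$ gives $S^*(B_v(y)B_v(0))=h^2G$.
Thus $B_v-hv$, which is its own reflection, has a vanishing two-point function. By Lemma \ref{lm:null}(1), $B_v=hv$.

The argument for $\bar T$ is the same. So $S^*$ satisfies the conformal Ward identities with central charge $c_*$ and we have
$\phi$ primary of weights $(h_*,h_*)$.

\paragraph{(b) The exact values.}
The Ward identities determine the correlation functions of two fields $\phi$ and any number of fields $T$ from the two-point function.
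They are the usual M\"obius covariant matrix elements of the Verma module with highest weight $(c_*,h_*)$.
We can therefore transport reflection positivity to the unit circle, with $\phi$ at $0$ and $\infty$.
Integrating the fields $T$ over circles inside $\bbD$, we find that the Hermitian form of this Verma module is positive semi-definite.
As $0<c_*<1$, Theorem \ref{th:FQS} gives $c_*=c_m$ and $h_*=h_{r,s}(m)$ for some $m,r,s$.

The sequence $c_m$ is increasing, and for fixed $j$ we have $c_p-c_{p-j}=12j\,p^{-3}(1+o(1))$.
By Proposition \ref{pr:c}, $m=p-1$ for all large $p$.

The weights $h_{r,s}(m)$ have the form $(N^2-1)/4m(m+1)$ with $N$ an integer.
Near $1$, consecutive values differ by $(1+o(1))/m$. The value $N=2m+3$ gives $h_{3,1}(m)=1+2/m$.
By Lemma \ref{lm:point},
\[
 h_*=1+\eta/2+O(\eta^2)=1+2/m+O(m^{-2}).
\]
Hence $h_*=h_{3,1}(p-1)$ for all large $p$. This completes the proof of Theorem \ref{th:main}. \qed

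\section{Outlook}\label{outlook}
The flow is expected to exist for every $p\ge4$. Our method needs the fixed point to be close to $M_p$, and it gives no information for small $p$.
It also says nothing about the long-distance behaviour for $\la<0$, where the theory is expected to be massive.

We have identified the infrared limit through its Virasoro symmetry, its central charge and the weights of $\phi$.
This determines the correlation functions with at most two fields $\phi$, up to the normalization of $\phi$.
We have not compared the higher correlation functions of $\phi$ with the integrals of \cite{DF85}.
Nor have we followed the fields $\phi_{r,s}$ outside $F$, for which \cite{Zam87} predicts a precise pattern of mixing.

Finally, the uniform bound uses little more than a gap in the spectrum which is large compared with the central charge,
and the renormalization group map uses little more than that bound.
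It would be interesting to apply them to the coupled minimal models of \cite{AB23},
whose infrared fixed points are conjectured to be irrational.

\end{document}
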